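\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[The Subelliptic Signorini Problem]{The Signorini Problem for H\"ormander Vector Fields: Optimal Regularity and Smoothness of the Regular Free Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Signorini problem for a divergence form operator built from an arbitrary system of H\"ormander vector fields, on a non-characteristic part of the boundary. For coefficients and data of intrinsic H\"older exponent $\alpha\neq 1/2$, we show that the horizontal gradient of a solution is H\"older continuous with the optimal exponent $\min\{\alpha,1/2\}$. For smooth data, the regular free boundary is a $C^\infty$ submanifold in the Euclidean sense. The proofs use no monotonicity formula. They rest on a Liouville theorem in Carnot groups and on the linearization scheme of Andersson and of R\"uland and Shi, which we carry out to arbitrary order.
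\end{abstract}

\subjclass[2020]{Primary 35R35; Secondary 35H20}
\keywords{Signorini problem, H\"ormander vector fields, Heisenberg group, optimal regularity, free boundary regularity, linearization}

\maketitle

\section{Introduction}

\subsection{Problem and setting}
Solutions of the Signorini problem for the Laplacian are $C^{1,1/2}$, and their free boundary is smooth near the points of vanishing order $3/2$. The purpose of this article is to establish both statements for \emph{subelliptic} operators.

Let $\Omega\subset\R^n$, $n\geq 2$, be a bounded domain. Let $X=(X_1,\dots,X_m)$ be smooth vector fields which, together with their iterated commutators, span $\R^n$ at each point. We write $d$ for the Carnot--Carath\'eodory distance and $B_r(p)$ for its balls. The space $C^{0,\alpha}_X$ consists of the bounded functions which are $\alpha$-H\"older continuous with respect to $d$, and $u\in C^{1,\alpha}_X$ means that $u, X_iu\in C^{0,\alpha}_X$. Similarly, $u\in S^{1,2}$ means that $u,X_iu\in L^2$.

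For $\rho\in C^\infty(\Omega)$ we set $\Omega^+=\{\rho>0\}$ and $\M=\{\rho=0\}$. We assume that $\M$ is \emph{non-characteristic}, that is,
\[
X\rho\neq 0\quad\text{on }\M .
\]
Functions in $S^{1,2}(\Omega^+)$ then have traces in $L^2_{loc}(\M)$, since they are absolutely continuous along almost all integral curves of a transversal field. For some $\alpha\in(0,1)$ we are given
\begin{itemize}
\item a symmetric, uniformly positive definite matrix $a=(a^{ij})\in C^{0,\alpha}_X(\Omega,\R^{m\times m})$,
\item inhomogeneities $g\in C^{0,\alpha}_X(\Omega,\R^m)$ and $f\in L^\infty(\Omega)$,
\item an obstacle $\phi\in C^{1,\alpha}_X(\Omega)$.
\end{itemize}
A function $u\in S^{1,2}(\Omega^+)$ solves the \emph{Signorini problem} if $u\geq\phi$ on $\M$ and
\begin{equation}\label{eq:VI}
\int_{\Omega^+}(aXu+g)\cdot X\zeta+f\zeta\,dx\geq 0
\end{equation}
for all $\zeta\in S^{1,2}(\Omega^+)$ which vanish outside a compact subset of $\Omega$ and satisfy $u+\zeta\geq\phi$ on $\M$. The \emph{free boundary} $\Gamma_u$ is the boundary, relative to $\M$, of the \emph{contact set} $\M\cap\{u=\phi\}$.

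The simplest non-elliptic example to keep in mind is the sub-Laplacian of the Heisenberg group in a vertical half-space:
\begin{equation}\label{eq:Heis}
X_1=\p_1-\tfrac{x_2}{2}\p_3,\qquad X_2=\p_2+\tfrac{x_1}{2}\p_3,\qquad \rho=x_2 .
\end{equation}
The setting also contains the extension problem for the square root of a sub-Laplacian, where one adds a variable $y>0$ and the field $\p_y$.

\subsection{Main results and ideas}
Our first result concerns the solution.

\begin{thm}[Optimal regularity]\label{thm:opt}
Let $\alpha\in(0,1)$, $\alpha\neq1/2$, and $\beta=\min\{\alpha,1/2\}$. Each $p_0\in\M$ has a neighborhood $U$ such that all solutions of \eqref{eq:VI} satisfy
\[
\|u\|_{C^{1,\beta}_X(U\cap\overline{\Omega^+})}\leq C\big(\|u\|_{L^2(\Omega^+)}+\|\phi\|_{C^{1,\alpha}_X}+\|g\|_{C^{0,\alpha}_X}+\|f\|_{L^\infty}\big).
\]
The constant depends only on $\Omega,X,\rho,p_0,\alpha$ and on the ellipticity and the H\"older norm of $a$.
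\end{thm}

The exponent $1/2$ cannot be raised, because $\Ree(x_1+ix_2)^{3/2}$ is a solution for \eqref{eq:Heis}. For $\alpha=1/2$ a logarithm is lost already in the elliptic case \cite{RS17}. At characteristic points even the Dirichlet problem fails to satisfy such estimates \cite{Je81}.

The second result describes the free boundary.

\begin{thm}[Regular free boundary]\label{thm:fb}
Let $\alpha\in(1/2,1)$ and let $u$ solve \eqref{eq:VI}. At each $p\in\Gamma_u$ one of the following holds for all small $r$, with positive constants $c,C$:
\begin{itemize}
\item[(i)] $cr^{3/2}\leq\sup_{B_r(p)\cap\M}(u-\phi)\leq Cr^{3/2}$,
\item[(ii)] $\sup_{B_r(p)\cap\M}(u-\phi)\leq Cr^{1+\alpha}$.
\end{itemize}
The points of type (i), which we call regular, form a relatively open subset of $\Gamma_u$. If $a,g,f,\phi$ are smooth, this subset is an $(n-2)$-dimensional $C^\infty$ submanifold of $\R^n$.
\end{thm}

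There is no restriction on the step of the vector fields, and they need be neither equiregular nor left-invariant on a group. Smoothness is meant in the ordinary sense. This is much more than intrinsic $C^{1,\gamma}$ regularity, which in \eqref{eq:Heis} would only describe $\Gamma_u$ as a graph $x_1=G(x_3)$ with $G\in C^{0,(1+\gamma)/2}$.

Our starting point is the scheme which R\"uland and Shi \cite{RS17}, building on Andersson \cite{An16}, used for elliptic operators with H\"older coefficients. One first derives almost optimal regularity from a Liouville theorem. One then subtracts, at each scale, the closest $3/2$-homogeneous model solution and blows up the remainder. The limit solves a linear mixed boundary value problem, and the almost optimal estimate excludes its modes of order below $3/2$.

In \cite{RS17} the compactness of the remainders comes from the Weiss energy and the epiperimetric inequality. For a sub-Laplacian no such tools are known. Moreover the problem is not a perturbation of a Euclidean one, since the blow-up limits live on a non-commutative group. We use three further ingredients.
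\begin{itemize}
\item Global solutions of subquadratic growth in a Carnot group depend only on the horizontal variables (Lemma \ref{lem:Liouville}). The reason is that they are convex along the center, where their growth is sublinear.
\item The difference of a solution and an approximate solution obeys energy and sup bounds, however their free boundaries are situated (Lemma \ref{lem:lin}). This replaces the Weiss energy.
\item Since these bounds apply to every approximate solution, the linearization can be repeated around formal solutions with a curved free boundary. This gives expansions of all orders (Proposition \ref{prop:all}), and hence smoothness without a hodograph transform or a boundary Harnack inequality.
\end{itemize}

\subsection{Background}
For the Laplacian, optimal regularity is due to Athanasopoulos and Caffarelli \cite{AC04}. The $C^{1,\gamma}$ regularity of the regular free boundary was proved in \cite{ACS08}, and its smoothness in \cite{KPS15} and \cite{DS16}. Uniformly elliptic variable coefficients are treated in \cite{KRS15,KRS16,RS17}, and quasilinear equations in the recent preprint \cite{Q26}. We refer to \cite{FR20} for a survey. Blow-up arguments without monotonicity formulas were developed in \cite{An16} for the Lam\'e system and in \cite{CRS17} for nonlocal operators. Our selection of scales is modeled on these works and on \cite{RS17}. Comparing a solution with the average of two translates is a familiar device for proving semiconvexity in obstacle problems.

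On the subelliptic side, the closest results concern the \emph{thick} obstacle problem. Danielli, Garofalo and Salsa \cite{DGS03} proved its optimal regularity in Carnot groups. Danielli, Garofalo and Petrosyan \cite{DGP07} obtained $C^{1,\gamma}$ regularity of its free boundary in groups of step two. Schauder estimates for the linear Dirichlet problem at non-characteristic points go back to Jerison \cite{Je81} in the Heisenberg group. They were extended to Carnot groups in \cite{BCC19} and, by a compactness method, in \cite{BGM19}.

The classical route to the thin problem is obstructed. Almgren's frequency is known to be monotone in Carnot groups only under additional hypotheses on the solution \cite{GL90,GR15}, and unique continuation can fail for sums of squares with a smooth potential \cite{Ba86}. To the best of our knowledge, Theorems \ref{thm:opt} and \ref{thm:fb} are new even for \eqref{eq:Heis} with $a=I$ and zero data. We do not study the structure of the set of points of type (ii).

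\subsection{Outline}
Section \ref{sec:almost} sets up the rescalings and proves the Liouville theorem and the almost optimal regularity. In Section \ref{sec:opt} we linearize around the model solutions and deduce Theorem \ref{thm:opt}. Section \ref{sec:fb} contains the higher order expansions and the proof of Theorem \ref{thm:fb}. Three auxiliary lemmas are proved in the Appendix, Section \ref{sec:app}.

\section{Almost Optimal Regularity}\label{sec:almost}

In this section we prove $C^{1,\beta}_X$ estimates for $\beta<1/2$ (Proposition \ref{prop:Hoelder}). We first pass to coordinates in which the boundary is flat and the blow-up limits live on one fixed group.

\subsection{Normalization and energy estimates}
Replacing $u$ by $u-\phi$ and $g$ by $g+aX\phi$, we assume that $\phi=0$. By homogeneity we assume that $\|u\|_{L^2}+\|g\|_{C^{0,\alpha}_X}+\|f\|_{L^\infty}\leq1$. Near $p_0$ we multiply $X$ by a smooth invertible matrix so that
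\begin{equation}\tag{N}\label{eq:N}
X_i\rho=\delta_{im},\qquad i=1,\dots,m .
\end{equation}
This preserves the form of \eqref{eq:VI} and changes $d$ by a bounded factor.

Let $k_0$ be the step of $X$ at $p_0$. Let $\G=\R^N$ be the free nilpotent group of step $k_0$ on $m$ generators, in exponential coordinates. We fix a basis $Y_1,\dots,Y_N$ of left-invariant fields, where $Y_1,\dots,Y_m$ are the generators and $Y_j$ is a commutator of length $w_j$. We use the notation
\begin{gather*}
\delta_t\xi=(t^{w_j}\xi_j)_j,\qquad |\xi|=\max_j|\xi_j|^{1/w_j},\qquad \xi^h=(\xi_1,\dots,\xi_m),\qquad y=\xi_m,\\
\G^+=\{y>0\},\quad \G'=\{y=0\},\quad Q_R=\{|\xi|<R\},\quad Q_R^+=Q_R\cap\G^+,\quad Q_R'=Q_R\cap \G'.
\end{gather*}
The following facts are due to Rothschild and Stein \cite{RoS76}; see also \cite{HM78} for (F1) and \cite{NSW85} for (F3).
\begin{itemize}
\item[(F1)] There are smooth fields $\tilde X_i=X_i+\sum_lb_{il}(x,x'_1,\dots,x'_{l-1})\p_{x_l'}$ near $(p_0,0)\in\R^n\times\R^{N-n}$ which are free up to step $k_0$. Their commutators $\tilde X_1,\dots,\tilde X_N$ corresponding to $Y_1,\dots,Y_N$ form a frame.
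\item[(F2)] Let $\Theta_p(\xi)=\exp(\sum_j\xi_j\tilde X_j)p$. For $i\le m$, the pull-back $X_i^{p,t}$ of $t\tilde X_i$ under $\Theta_p\circ\delta_t$ is smooth in $(p,t,\xi)$ up to $t=0$, and $X_i^{p,0}=Y_i$.
\item[(F3)] The lifted distance between $p$ and $\Theta_p(\xi)$ is comparable to $|\xi|$.
\end{itemize}

Regarded as a function of $(x,x')$, $u$ solves \eqref{eq:VI} for the lifted fields. Indeed, the average of an admissible $\zeta$ in $x'$ is admissible. By the triangular form in (F1), its $X_i$-derivative is the average of $\tilde X_i\zeta$. Horizontal curves project and lift with the same length, so small lifted balls project onto the balls $B_r(p)$. The lifted free boundary is locally $\Gamma_u\times\R^{N-n}$. It therefore suffices to prove both theorems for the lifted problem, and we drop the tildes.

Base points will lie in a neighborhood of $p_0$ which is shrunk finitely many times. Scales satisfy $t\leq t_0$, and $t$ is taken small in terms of $R$ whenever a box $Q_R$ is fixed.

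By \eqref{eq:N} all commutators annihilate $\rho$. Hence
\[
\rho(\Theta_p\xi)=\rho(p)+y,\qquad X_i^{p,t}y=\delta_{im},
\]
so for $p\in\M$ the domain becomes $\G^+$. We call a function $\ell(\xi)=c+e\cdot\xi^h$ \emph{affine}, with \emph{slope} $e$. Every smooth $F$ satisfies
\begin{equation}\label{eq:Taylor}
F(\Theta_q\xi)=F(q)+XF(q)\cdot\xi^h+O(|\xi|^2).
\end{equation}
Thus, if $d(p,q)\leq Ct$, an affine function of slope $e$ in the chart $\Theta_p$ agrees on $\Theta_q(Q_t)$, up to $O(|e|t^2)$, with an affine function of slope $e+O(|e|t)$ in the chart $\Theta_q$.

Let $J_p$ be the Jacobian of $\Theta_p$. For $p\in\M$ the rescaled bilinear form is
\[
\B(v,\zeta)=\int_{\G^+}a^{p,t}X^{p,t}v\cdot X^{p,t}\zeta\,d\xi,\qquad a^{p,t}=\frac{(a\circ\Theta_p)J_p}{J_p(0)}\circ\delta_t=a(p)+O(t^\alpha).
\]
We omit the indices $p,t$ when they are clear. A \emph{test function} in $Q_R$ is an element of $S^{1,2}(Q_R^+)$ which vanishes outside a compact subset of $Q_R$. It need not vanish on $\G'$. We put $\|\zeta\|_*=\int_{\G^+}|X\zeta|+|\zeta|$. The divergence theorem gives
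\begin{equation}\label{eq:div}
\int_{\G^+}X_i\zeta=-\delta_{im}\int_{\G'}\zeta-\int_{\G^+}\zeta\diver X_i,\qquad \diver X_i=O(t).
\end{equation}
In particular $\int_{\G'}|\zeta|\leq C\|\zeta\|_*$.

\begin{defi}
A function $v\in S^{1,2}(Q_R^+)$ is an \emph{$\epsilon$-solution} with obstacle $\psi$ and load $\lambda\in\R$ if $v\geq\psi$ on $Q_R'$ and
\[
\B(v,\zeta)+\lambda\int_{\G'}\zeta\geq-\epsilon\|\zeta\|_*
\]
for all test functions with $v+\zeta\geq\psi$ on $Q'_R$. If $\psi$ and $\lambda$ are not mentioned, they are zero.

We call $v_+$ an \emph{$\epsilon$-subsolution} in $Q_R$ if $\B(v,\zeta)\leq\epsilon\|\zeta\|_*$ for all $\zeta=\chi^2(v-c)_+$ with $c\geq0$ and $\chi\in C^\infty_0(Q_R,[0,1])$.
\end{defi}

By \eqref{eq:div}, subtracting an affine function of slope $e$ from an $\epsilon$-solution lowers the load by $(a(p)e)_m$ and raises $\epsilon$ by at most $C_R|e|t^\alpha$. In the same way, if $\ell$ is affine with slope $e$, then
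\begin{equation}\label{eq:resc}
\begin{split}
&(u\circ\Theta_p-\ell)\circ\delta_t\ \text{ is a }C_R(1+|e|)t^{1+\alpha}\text{-solution in }Q_R\\
&\text{with obstacle }-\ell\circ\delta_t\text{ and load }-t\,(a(p)e+g(p))_m .
\end{split}
\end{equation}

\begin{lem}[Energy estimates]\label{lem:energy}
There is $\epsilon_0\in(0,1)$ such that the following holds, uniformly in $p$ and in small $t\geq0$.
\begin{itemize}
\item[(i)] Test functions in $Q_R$, extended by zero, satisfy
\[
\|\zeta\|_{H^{\epsilon_0}(\R^N)}\leq C_R\big(\|X\zeta\|_{L^2(\G^+)}+\|\zeta\|_{L^2(\G^+)}\big).
\]
\item[(ii)] If $v_+$ is an $\epsilon$-subsolution in $Q_{2R}$, then
\[
\sup_{Q_R^+}v_++\|Xv_+\|_{L^2(Q_R^+)}\leq C_R\big(\|v_+\|_{L^2(Q^+_{2R})}+\epsilon\big).
\]
\end{itemize}
The same holds on full boxes, when there is no boundary.
\end{lem}

In particular $u$ is bounded near $p_0$.

The limit problems involve a constant positive definite symmetric matrix $A$ and the form $\B_A(v,\zeta)=\int AYv\cdot Y\zeta$, where $Y=(Y_1,\dots,Y_m)$. We call the following problems \emph{global}:
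\begin{itemize}
\item the Signorini problem for $\B_A$ in $\G^+$ with zero data;
\item the linear problems in $\G^+$ in which $v=0$ on a set $\Lambda\subset\G'$, and $\B_A(v,\zeta)=0$ for all test functions vanishing on $\Lambda$. Here $\Lambda$ is $\G'$ (Dirichlet), empty (Neumann), or a half-space $\G'\cap\{e\cdot\xi^h\leq0\}$ (mixed);
\item the equation $\B_A(v,\cdot)=0$ in all of $\G$.
\end{itemize}

\begin{lem}[Compactness]\label{lem:compact}
Let $t_k\to0$ and $a(p_k)\to A$. Suppose that $v_k$ and $X^{p_k,t_k}v_k$ are bounded in each $L^2(Q_R^+)$. Then along a subsequence $v_k\to v$ and $X^{p_k,t_k}v_k\rightharpoonup Yv$ in each $L^2(Q_R^+)$, and the traces converge weakly. If the $v_k$ are $o(1)$-solutions in each $Q_R$, then $v$ solves the global Signorini problem.

Moreover, in the linear global problems it suffices to test with smooth functions whose support does not meet $\Lambda$.
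\end{lem}

Both lemmas are proved in the Appendix.

\subsection{A Liouville theorem}
The model solutions are those of the Euclidean problem.

\begin{defi}
Let $\E_A$ be the cone of all functions
\[
h(\xi)=\Ree(e\cdot\xi^h+iby)^{3/2},\qquad e\in\R^m,\quad (Ae)_m=0,\quad b=(Ae\cdot e/A^{mm})^{1/2}.
\]
We write $|h|=\sup_{Q_1^+}|h(\xi)|$ and $\Lambda_h=\G'\cap\{h=0\}$.
\end{defi}

The set $\E_A\setminus\{0\}$ is a $C^1$ submanifold of each space $C(\overline{Q_R^+})$, and it depends on $A$ in a $C^1$ manner.

\begin{lem}[Liouville]\label{lem:Liouville}
Let $v$ solve a global problem, with $|v(\xi)|\leq C(1+|\xi|)^\gamma$ for some $\gamma<2$. Then $v$ depends only on $\xi^h$. Furthermore:
\begin{itemize}
\item[(i)] $v$ is affine in the Dirichlet, Neumann and boundaryless cases, and in the Signorini case if $\gamma<3/2$.
\item[(ii)] In the Signorini case, if $v=O(|\xi|^{5/4})$ at the origin, then $v\in\E_A$.
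\item[(iii)] In the mixed case with $\Lambda=\Lambda_h$, $h\in\E_A\setminus\{0\}$, if $v=O(|\xi|^{5/4})$ at the origin, then $v$ is tangent to $\E_A$ at $h$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: Subsolutions.} If $v,v',v''$ solve the same global problem, then $(2v-v'-v'')_+$ is a $0$-subsolution. This is clear for the linear problems. In the Signorini case, $\zeta=\chi^2(2v-v'-v''-c)_+$ satisfies $0\leq\zeta\leq2v$ on $\G'$. Hence $\B_A(v,\zeta)\leq0$, while $\B_A(v',\zeta)\geq 0$ and $\B_A(v'',\zeta)\geq0$. Taking $v''=v'$, we see that $(v-v')_\pm$ are subsolutions, and so are $v_\pm$.

Let $\|\cdot\|_R$ be the averaged $L^2$ norm on $Q_R^+$ (on $Q_R$ if there is no boundary). By Lemma \ref{lem:energy} and dilation, each of these subsolutions $w$ satisfies
\begin{equation}\label{eq:subs}
\sup_{|\xi|<R}w+R\|Yw\|_R\leq C\|w\|_{2R}.
\end{equation}

\emph{Step 2: Vertical invariance.} Let $\G_j$ be the normal subgroup corresponding to the basis vectors of weight at least $j$. We argue by downward induction. Assume that $j\geq2$ and that $v$ is invariant under $\G_{j+1}$, which is trivially true for $j=k_0$. Fix $\omega\in\G_j$. It is central modulo $\G_{j+1}$, so $w(\omega\xi)=w(\xi\omega)$ for all $\G_{j+1}$-invariant functions $w$.

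By Chow's theorem, $\omega$ is a finite product of factors $\exp(sY_i)$ with $i\leq m$. Modulo $\G_{j+1}$ it equals $\exp(TY_m)\,\omega\exp(-TY_m)$. For large $T$, the broken horizontal path described by this product stays in $\G^+$ whenever it starts there. We integrate along the path and use that right translations preserve Lebesgue measure. For $\G_{j+1}$-invariant $w$ and large $R$ this gives
\begin{equation}\label{eq:path}
\|w(\omega\,\cdot)-w\|_R\leq C_\omega\|Yw\|_{CR}.
\end{equation}

Left translation by $\omega$ preserves $Y$ and $\xi^h$, so $v(\omega^{\pm1}\cdot)$ are solutions. Using \eqref{eq:subs} and \eqref{eq:path} twice, we obtain
\[
\|v(\omega\,\cdot)-v\|_R\leq CR^{\gamma-1},\qquad \|2v-v(\omega\,\cdot)-v(\omega^{-1}\cdot)\|_R\leq CR^{\gamma-2}.
\]
Now apply the sup bound in \eqref{eq:subs} and let $R\to\infty$. It follows that $2v\leq v(\omega\,\cdot)+v(\omega^{-1}\cdot)$. For almost every $\xi$ the sequence $k\mapsto v(\omega^k\xi)$, $k\in\mathbb Z$, is therefore convex. It is also $O(|k|^{\gamma/j})=o(|k|)$, and hence constant. This completes the induction, and $v=v(\xi^h)$.

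\emph{Step 3: The Euclidean problem.} Test with products of a function of $\xi^h$ and a cut-off in the remaining variables. The derivatives in those variables integrate to zero, because the coefficient of $\p_j$ in $Y_i$ is independent of $\xi_j$. So $v$ solves the corresponding Euclidean problem in $m$ variables. After a linear change of variables, $A=I$.

The linear cases of (i) follow by reflection. A Euclidean Signorini solution of growth $\gamma<2$ is either affine in the half-space or a tangential translate of an element of $\E_I$; see \cite[Lemma 2.3]{RS17} and \cite{An16}. This gives the rest of (i), and (ii).

For (iii), let $h=\Ree z^{3/2}$ with $z=\xi_1+iy$. A finite energy solution of the Euclidean mixed problem is an orthogonal sum of homogeneous solutions. Those of degree below $2$ are spanned by $\Ree z^{1/2}$, $\Ree z^{3/2}$ and $\xi_j\Ree z^{1/2}$, $1<j<m$; see \cite[Lemma 2.2 and Appendix]{RS17}, applied to the even reflection. The bound at the origin excludes the first function, and the others span the tangent space.
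\end{proof}

\subsection{Almost optimal regularity}
We state the next result so that it also reduces Theorem \ref{thm:opt} to an estimate at free boundary points.

\begin{prop}[H\"older continuity of the gradient]\label{prop:Hoelder}
Let $0<\beta\leq\alpha$. Assume either that $\beta<1/2$, or that $\beta=1/2$ and that for each $q\in\Gamma_u$ near $p_0$ there is an affine $\ell_q$, with coefficients bounded by $C_0$, such that
\begin{equation}\label{eq:H}
|u\circ\Theta_q-\ell_q|\leq C_0|\xi|^{3/2}\quad\text{in }Q_{t_0}^+ .
\end{equation}
Then $u$ is bounded in $C^{1,\beta}_X$ near $p_0$, up to $\M$, by a constant depending only on $\beta$, $C_0$ and the quantities in Theorem \ref{thm:opt}.
\end{prop}

\begin{proof}
\emph{Step 1: Boundary points.} For $p\in\M$ let
\[
E(t)=\min_{\ell\text{ affine}}\ \sup_{Q_t^+}|u\circ\Theta_p-\ell|,
\]
and let $\ell_t$ be a minimizer, with slope $e_t$. We claim that $E(t)\leq Ct^{1+\beta}$.

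\emph{Step 1a: Blow-up.} If not, there are solutions, points $p_k$ and scales $t_k$ such that
\[
K_k:=t_k^{-1-\beta}E(t_k)\to\infty,\qquad E(t)\leq2K_kt^{1+\beta}\quad\text{for }t_k\leq t\leq t_0 .
\]
Since the solutions are bounded, $t_k\to0$. We may assume that $a(p_k)\to A$. Let
\[
v_k=\frac{(u\circ\Theta_{p_k}-\ell_{t_k})\circ\delta_{t_k}}{E(t_k)} .
\]
Its distance in $L^\infty(Q_1^+)$ from the affine functions equals $1$.

On $Q_t^+$ we have $|\ell_t-\ell_{2t}|\leq2E(2t)$. Summing over dyadic scales gives $|v_k|\leq C(1+|\xi|)^{1+\beta}$. It also gives $|e_{t_k}|\leq C(T)+CK_kT^\beta$ for each fixed small $T>0$, so that $|e_{t_k}|=o(K_k)$. By \eqref{eq:resc} and $\beta\le\alpha$, $v_k$ is an $o(1)$-solution in each $Q_R$, with an affine obstacle $\psi_k$ and a load $\lambda_k$.

\emph{Step 1b: The limit problem.} On $Q'_R$ we have $\psi_k\leq v_k\leq C_R$. If $\psi_k(0)\to-\infty$, this bound, being valid for every $R$, forces the tangential slope of $\psi_k$ to be $o(|\psi_k(0)|)$. Then $\psi_k\to-\infty$ locally uniformly on $\G'$. Otherwise $\psi_k|_{\G'}$ has bounded coefficients along a subsequence. We then subtract it from $v_k$ and assume that $\psi_k=0$.

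In both cases $-\chi^2v_k$ and $\chi^2$ are admissible for a cut-off $\chi$ and large $k$. They yield
\[
c\|\chi Xv_k\|_{L^2}^2+\lambda_k\int_{\G'}\chi^2v_k\leq C,\qquad \lambda_k\geq-C(1+\|\chi Xv_k\|_{L^2}).
\]
If the obstacle is inactive, testing with a negative multiple of $\chi^2$ gives the matching upper bound for $\lambda_k$. Hence $Xv_k$ is always locally bounded in $L^2$. Along a subsequence, one of two things happens.
\begin{itemize}
\item $\psi_k=0$ and $\lambda_k\to+\infty$. Then $\int_{\G'}\chi^2v_k\to0$.
\item $\lambda_k$ is bounded. We then add a bounded multiple of $y$ to $v_k$ to achieve $\lambda_k=0$.
\end{itemize}
By Lemma \ref{lem:compact}, $v_k$ converges to a global solution $v$. It solves the Dirichlet problem in the first case, and the Neumann or Signorini problem in the second. If $\beta<1/2$, then $v$ is affine by Lemma \ref{lem:Liouville}.

If $\beta=1/2$, we may use the proposition for smaller exponents, so the solutions are continuous. Suppose that the free boundary met $\Theta_{p_k}(Q_{Rt_k})$ for a fixed $R$ and infinitely many $k$. Then \eqref{eq:H} and \eqref{eq:Taylor} would bound $K_k$. So for large $k$ either $v_k=\psi_k$ on all of $Q_R'$, or $v_k>\psi_k$ on all of $Q'_R$. Thus $v$ solves the Dirichlet or the Neumann problem, and is again affine.

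\emph{Step 1c: Uniform convergence.} Let $e$ be the slope of $v$. Then $w_k=v_k-v$ is an $o(1)$-solution in $Q_2$ with obstacle $\psi_k-v\leq0$ and load $\lambda_k-(Ae)_m\geq0$, for large $k$. These signs make $(w_k)_+$ an $o(1)$-subsolution. Moreover, either this load vanishes, or $\psi_k=v=0$ and hence $w_k\geq0$ on $\G'$. In both cases $(-w_k)_+$ is an $o(1)$-subsolution too. By Lemma \ref{lem:energy}, $w_k\to0$ uniformly on $Q_1^+$. This contradicts the normalization and proves the claim.

\emph{Step 2: Interior points.} Let $R=\rho(p)>0$ and $p'=\exp(-RX_m)p\in\M$. Step 1 at $p'$, together with \eqref{eq:Taylor}, gives an affine $\ell$ with bounded coefficients such that
\[
|u\circ\Theta_p-\ell|\leq C(R+|\xi|)^{1+\beta}\quad\text{for }y>-R .
\]
We repeat Step 1 on the full boxes $Q_t$, $t\leq R$. Now $K_k\to\infty$ forces $t_k/R_k\to0$, and the slopes are estimated starting from the scale $TR_k$. The limit solves the equation in all of $\G$, so it is affine, and we reach the same contradiction.

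\emph{Step 3: Conclusion.} Summing over dyadic scales, we find for each $p\in\overline{\Omega^+}$ near $p_0$ an affine $\ell_p$ with bounded coefficients such that $|u\circ\Theta_p-\ell_p|\leq C|\xi|^{1+\beta}$. Compare $\ell_p$ and $\ell_q$ on a box of size $d(p,q)$ by means of \eqref{eq:Taylor}. Their values at the base points differ by at most $Cd(p,q)$, and their slopes by at most $Cd(p,q)^\beta$. Hence $u$ is continuous and differentiable along each $X_i$, and $Xu(p)$ is the slope of $\ell_p$.
\end{proof}

For $\alpha<1/2$ this proves Theorem \ref{thm:opt}.

\section{Optimal Regularity}\label{sec:opt}

From now on $\alpha>1/2$. By Proposition \ref{prop:Hoelder}, the flux $(aXu+g)_m$ is continuous on $\M$. It vanishes where $u>0$, as one sees by dividing \eqref{eq:resc}, with $\ell=\ell_p$, by $t$ and letting $t\to0$. It therefore vanishes at each $q\in\Gamma_u$. At such a point $u$ and its tangential derivatives vanish as well. Thus
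\[
u_q:=u\circ\Theta_q-X_mu(q)\,y
\]
satisfies
\begin{equation}\label{eq:uq}
|u_q|\leq C|\xi|^{5/4},\qquad u_q\circ\delta_t\text{ is a }C_Rt^{1+\alpha}\text{-solution in }Q_R .
\end{equation}

\subsection{Comparison and linearization}
We first describe the functions around which we linearize.

\begin{defi}
A Lipschitz function $P$ on $Q_R^+$ is an \emph{$\epsilon$-profile} with \emph{pressure} $\varpi\in C(Q'_R)$ if $P\geq0$, $\varpi\geq0$ and $\varpi P=0$ on $Q_R'$, and
\[
\Big|\B(P,\zeta)-\int_{\G'}\varpi\zeta\Big|\leq\epsilon\|\zeta\|_*\quad\text{for all test functions }\zeta .
\]
\end{defi}

\begin{lem}\label{lem:model}
In the chart at $p\in\M$ and scale $t$, each $h\in\E_{a(p)}$ is a $C_R|h|t^\alpha$-profile in $Q_R$, with pressure $-(a(p)Yh)_m$.
\end{lem}

\begin{proof}
The sign conditions are explicit. Let $|h|=1$ and $F=a(p)Yh$. This is a divergence free, locally bounded $W^{1,2}_{loc}$ field in the variables $\xi^h$. We have $\B(h,\zeta)=\int F\cdot X\zeta+O(t^\alpha)\|\zeta\|_*$. By \eqref{eq:div},
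\[
\int_{\G^+}F\cdot X\zeta=-\int_{\G'}F_m\zeta-\sum_{i,j\leq m}\int_{\G^+}\zeta\,(X_i\xi_j-\delta_{ij})\,\p_jF_i+O(t)\|\zeta\|_* .
\]
The matrix $(X_i\xi_j)_{i,j\le m}$ equals $I+O(t)$ in $C^1$. Inverting it, we express $\p_jF_i$ through $X_1F_i,\dots,X_mF_i$. A second integration by parts then bounds the sum by $Ct\|\zeta\|_*$.
\end{proof}

\begin{lem}[Linearization]\label{lem:lin}
\
\begin{itemize}
\item[(i)] Let $w$ be an $\epsilon$-solution and $P$ an $\epsilon$-profile in $Q_{2R}$. Then
\[
\sup_{Q_R^+}|w-P|^2+\int_{Q_R^+}|X(w-P)|^2+\int_{Q_R'}\varpi w\leq C_R\Big(\int_{Q_{2R}^+}|w-P|^2+\epsilon^2\Big).
\]
\item[(ii)] Let $t_k\to0$, $a(p_k)\to A$ and $\epsilon_k\to0$. In each $Q_R$ let $w_k$ be $o(\epsilon_k)$-solutions and $P_k$ be $o(\epsilon_k)$-profiles. Assume that $P_k$ and its pressure converge locally uniformly to some $h\in\E_A\setminus\{0\}$ and its pressure. If $v_k=(w_k-P_k)/\epsilon_k$ is locally uniformly bounded, then a subsequence converges in $L^2_{loc}$ to a solution of the global mixed problem with $\Lambda=\Lambda_h$.
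\end{itemize}
\end{lem}

\begin{proof}
(i) The function $\zeta=\chi^2(w-P-c)_+$ satisfies $\zeta\leq w$ on $\G'$. So $-\zeta$ is admissible for $w$, and
\[
\B(w-P,\zeta)+\int_{\G'}\varpi\zeta\leq2\epsilon\|\zeta\|_* .
\]
The function $\zeta=\chi^2(P-w-c)_+$ satisfies $0\le\zeta\leq P$ on $\G'$. So $\varpi\zeta=0$, and $\B(P-w,\zeta)\leq2\epsilon\|\zeta\|_*$. Lemma \ref{lem:energy} now bounds the first two terms. The third is bounded by the displayed inequality with $c=0$, since $\varpi(w-P)_+=\varpi w$.

(ii) By (i) and Lemma \ref{lem:compact}, a subsequence converges to some $v$, and $\int_{Q'_R}\varpi_kv_k\leq C_R\epsilon_k$. On compact subsets of the relative interior of $\Lambda_h$ we have $\varpi_k\geq c>0$ for large $k$, and therefore $v_k\geq0$. Hence $v=0$ on $\Lambda_h$.

On compact subsets of $\G'\setminus\Lambda_h$ we have $w_k,P_k\geq c>0$ and $\varpi_k=0$. So $\B(v_k,\zeta)\to0$ for every smooth $\zeta$ supported away from $\Lambda_h$. The last statement of Lemma \ref{lem:compact} concludes the proof.
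\end{proof}

\subsection{Optimal regularity}
We can now expand $u$ at every free boundary point, with uniform constants.

\begin{prop}[First expansion]\label{prop:first}
For each $q\in\Gamma_u$ near $p_0$ there is $h_q\in\E_{a(q)}$ with $|h_q|\leq C$ and
\[
|u_q-h_q|\leq C|\xi|^{1+\alpha}\quad\text{in }Q_{t_0}^+ .
\]
\end{prop}

\begin{proof}
Let $E(t)=\min_{h\in\E_{a(q)}}\sup_{Q_t^+}|u_q-h|$, and let $h_t$ be a minimizer. By homogeneity,
\begin{equation}\label{eq:dyadic}
\sup_{Q_1^+}|h_t-h_{2t}|\leq Ct^{-3/2}E(2t).
\end{equation}
It suffices to show that $E(t)\leq Ct^{1+\alpha}$, since \eqref{eq:dyadic} is then summable over dyadic scales.

\emph{Step 1: Choice of the scale.} By \eqref{eq:uq}, for every $t_*>0$ the quantity
\[
\sup_{0<t\leq t_0}\frac{E(t)}{t^{5/4}\max\{t,t_*\}^{\alpha-1/4}}
\]
is finite. We must bound it independently of $t_*$, $q$ and $u$. Suppose that it tends to infinity along a sequence. Choose $t_k$ at which half of the supremum is attained, and put $E_k=E(t_k)$. Then $t_k\to0$ and
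\begin{equation}\label{eq:select}
t_k^{1+\alpha}=o(E_k),\qquad E(Rt_k)\leq2E_k\max\{R^{5/4},R^{1+\alpha}\}\quad\text{for }0<R\leq t_0/t_k .
\end{equation}

Let $w_k=u_{q_k}\circ\delta_{t_k}$, $H_k=h_{t_k}\circ\delta_{t_k}$ and $v_k=(w_k-H_k)/E_k$. As $5/4<3/2<1+\alpha$, summing \eqref{eq:dyadic} upwards and downwards from $t_k$ gives
\begin{equation}\label{eq:twosided}
|v_k|\leq C\max\{|\xi|^{5/4},|\xi|^{1+\alpha}\}.
\end{equation}
By \eqref{eq:uq}, $w_k$ is an $o(E_k)$-solution in each $Q_R$, and $|H_k|\leq Ct_k^{5/4}$. By Lemma \ref{lem:model}, every element of $\E_{a(q_k)}$ of size $O(t_k^{5/4})$ is an $o(E_k)$-profile. We may assume that $a(q_k)\to A$.

\emph{Step 2: A better approximation.} We claim that along a subsequence there are $H_k'\in\E_{a(q_k)}$ with
\begin{equation}\label{eq:better}
\|w_k-H_k'\|_{L^2(Q_2^+)}=o(E_k).
\end{equation}

\emph{Case a: $|H_k|/E_k$ is bounded.} By Lemmas \ref{lem:energy} and \ref{lem:compact}, $w_k/E_k$ converges to a global Signorini solution $H$ which obeys a bound of the form \eqref{eq:twosided}. Lemma \ref{lem:Liouville} (ii) gives $H\in\E_A$. We choose $H_k'$ with $H'_k/E_k\to H$.

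\emph{Case b: $|H_k|/E_k\to\infty$.} We may assume that $H_k/|H_k|\to h\in\E_A\setminus\{0\}$. Apply Lemma \ref{lem:lin} (ii) to $w_k/|H_k|$ and $H_k/|H_k|$, with $\epsilon_k=E_k/|H_k|$. It shows that $v_k$ converges to a solution $v$ of the mixed problem. By \eqref{eq:twosided} and Lemma \ref{lem:Liouville} (iii), $v$ is tangent to $\E_A$ at $h$. We can therefore choose $H'_k$ with $(H_k'-H_k)/E_k\to v$.

\emph{Step 3: Conclusion.} In both cases $|H_k'|\leq Ct_k^{5/4}$. Lemma \ref{lem:lin} (i) turns \eqref{eq:better} into $\sup_{Q_1^+}|w_k-H_k'|=o(E_k)$. This contradicts the definition of $E_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
It remains to treat $\alpha>1/2$. Proposition \ref{prop:first} gives \eqref{eq:H}, so Proposition \ref{prop:Hoelder} applies with $\beta=1/2$.
\end{proof}

\section{Free Boundary Regularity}\label{sec:fb}

Proposition \ref{prop:first} gives the alternative in Theorem \ref{thm:fb}: a point $q$ is of type (i) if $h_q\neq0$, and of type (ii) if $h_q=0$. The convergence $t^{-3/2}u_q\circ\delta_t\to h_q$ is uniform in $q$. Hence $q\mapsto h_q$ is continuous, and the regular set is open in $\Gamma_u$. This section proves that it is smooth when the data are smooth.

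Since $a^{mm}>0$, the Cauchy problem on $\M$ can be solved in formal power series in $\rho$. By Borel's lemma there is a smooth function which vanishes on $\M$, has zero flux there, and satisfies the interior equation to infinite order on $\M$. After subtracting it from $u$, we have $g=0$ and $f=O(\rho^k)$ for every $k$. Consequently $u_q=u\circ\Theta_q$, and
\begin{equation}\label{eq:flat}
u_q\circ\delta_t\text{ is an }O(t^k)\text{-solution in }Q_R\text{ for all }k\text{ and }R .
\end{equation}

Fix a regular point $p$, and let $q$ range over a small compact neighborhood of $p$ in $\Gamma_u$. All constants below are uniform in $q$. After relabeling $X_1,\dots,X_{m-1}$ and changing a sign, the vector $e$ of $h_q$ satisfies $e_1\geq c>0$. We write $s=\xi_1$, and denote by $\eta\in\R^{N-2}$ the coordinates other than $s$ and $y$. Then
\[
h_q=c^0\Ree\big(s-G^0(\eta)+\tau^0y\big)^{3/2},\qquad c^0>0,\quad\Imm\tau^0>0,
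\]
where $G^0$ is linear in the variables of weight one. Degrees of polynomials in $\eta$ are always counted with the weights $w_j$.

\subsection{Formal solutions}
Fix a large integer $J$. A \emph{parameter} is a tuple $\Pi=(G,c_0,\dots,c_J)$ of real polynomials in $\eta$ of degree at most $J$. A monomial of degree $k$ has \emph{order} $k+\frac12$ if it occurs in $G$, and order $k+\frac32+j$ if it occurs in $c_j$. The parameter $\Pi^0=(G^0,c^0,0,\dots,0)$ has order $3/2$. We define $\Pi_t$ by multiplying each monomial of order $\mu$ by $t^{\mu-3/2}$.

Let $\mathcal L=-X^*aX$ and $\mathcal N=(aX\,\cdot)_m$ be the operator and the flux in the chart at $q$ and scale $t$. Set
\[
z=re^{i\theta}=s-G(\eta)+\tau(\eta)y,\qquad 0\leq\theta\leq\pi .
\]
Here $\tau(\eta)$ is determined by $\Imm\tau>0$ and by the quadratic equation $aXz\cdot Xz=0$ at the point $s=G(\eta)$, $y=0$. It is well defined and smooth wherever $X_1(s-G)\neq0$. This holds on any given bounded set if $(\Pi,t)$ is close to $(\Pi^0,0)$.

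In the coordinates $(z,\eta)$,
\[
\mathcal L=b(\eta)\Delta_z+\mathcal L',\qquad \mathcal N=b'(\eta)\p_{\Imm z}+\mathcal N',\qquad b,b'>0 .
\]
By the choice of $\tau$, the coefficients of the second $z$-derivatives in $\mathcal L'$ and of the first $z$-derivatives in $\mathcal N'$ vanish at $z=0$.

We now use the classical ansatz for edge asymptotics \cite{Kon67}. Let $L$ be a real constant and $\mathfrak l=\log r+L$. Let $\K_\kappa$ denote the finite sums $r^\kappa\sum_l\mathfrak l^{\,l}\varphi_l(\theta,\eta)$ with smooth $\varphi_l$. After Taylor expansion of the coefficients in $z$, $\mathcal L'$ maps $\K_\kappa$ into $\K_{\kappa-1}+\K_\kappa+\cdots$, and $\mathcal N'$ maps it into $\K_\kappa+\K_{\kappa+1}+\cdots$.

Put $P_0=c_0(\eta)\Ree z^{3/2}$. For $1\leq j\leq J$ and $\kappa=\frac32+j$, we define $P_j\in\K_\kappa$ by four requirements:
\begin{itemize}
\item the $\K_{\kappa-2}$ term of $\mathcal L(P_0+\dots+P_j)$ vanishes;
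\item the $\K_{\kappa-1}$ term of $\mathcal N(P_0+\dots+P_j)$ vanishes at $\theta=0$;
\item $P_j=0$ at $\theta=\pi$;
\item the Fourier coefficient of $\cos\kappa\theta$ in $\varphi_0$ is $c_j(\eta)$.
\end{itemize}
This is a triangular system for the $\varphi_l$, governed by the operator $\p_\theta^2+(\kappa+\p_{\mathfrak l})^2$. Under the mixed boundary conditions, the kernel of $\p_\theta^2+\kappa^2$ is spanned by $\cos\kappa\theta$. Since $2\kappa(l+1)\neq0$, the solvability condition for $\varphi_l$ fixes the multiple of $\cos\kappa\theta$ in $\varphi_{l+1}$. Hence $P_j$ exists and is unique, and its coefficients $\varphi_l$ do not depend on $L$.

We set $P[\Pi,t,L]=P_0+\dots+P_J$ and $P[\Pi]=P[\Pi,1,0]$. The latter is defined near the origin of the unscaled chart. The recursion commutes with dilations, so
\begin{equation}\label{eq:cov}
t^{-3/2}P[\Pi]\circ\delta_t=P[\Pi_t,t,\log t].
\end{equation}
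On a fixed box, and for $(\Pi,t)$ near $(\Pi^0,0)$, the construction has the following properties.
\begin{itemize}
\item[(P1)] $P[\Pi,t,L]$ is a polynomial in $L$ whose coefficients are $C^{1,1/2}$ in $(\xi,\Pi,t)$, in the Euclidean sense. Moreover $P[\Pi^0,0,L]=h_q$.
\item[(P2)] $|\mathcal LP|\leq C(1+|L|)^Cr^J$, and $|\mathcal NP|\leq C(1+|L|)^Cr^{J+1}$ at $\theta=0$.
\end{itemize}
For (P1), note that $z$ and the $\varphi_l$ depend smoothly on $(\Pi,t)$, and that $P_0$ contains no logarithm.

For a parameter $\sigma$ we define a function on all of $\G^+$ by
\[
S[\sigma]=\frac{d}{d\epsilon}\Big|_{\epsilon=0}P[\Pi^0+\epsilon\sigma,0,0].
\]
If $\sigma$ has order $\mu$, the analogue of \eqref{eq:cov} on the group gives
\begin{equation}\label{eq:quasi}
t^{-\mu}S[\sigma]\circ\delta_t=\p_\Pi P[\Pi^0,0,\log t]\,\sigma ,
\end{equation}
which is a polynomial in $\log t$. We call $\Pi$ \emph{admissible} if $\Pi-\Pi^0$ contains only monomials of order at least $5/2$.

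\begin{lem}[Curved profiles]\label{lem:curved}
Fix $R$, and let $\Pi$ range over a bounded set of admissible parameters. Let $t$ be small, and let $\sigma$ have order $\mu\geq5/2$ with $|\sigma|\leq t^{-1/4}$. Then $t^{-3/2}P[\Pi+\sigma]\circ\delta_t$ is an $O(t^{J/2})$-profile in $Q_R$. As $t\to0$, this function and its pressure converge uniformly to $h_q$ and its pressure. Moreover
\begin{equation}\label{eq:quad}
\sup_{Q_{Rt}^+}\big|P[\Pi+\sigma]-P[\Pi]-S[\sigma]\big|\leq C|\sigma|t^{\mu+1/4}.
\end{equation}
\end{lem}

\begin{proof}
We first use \eqref{eq:cov} at the intermediate scale $\sqrt t$. There the parameter is within $O(t^{1/4})$ of $\Pi^0$, and the region of interest has $r\leq C\sqrt t$. Thus
\[
P=c_0r^{3/2}(1+o(1))\ \text{ at }\theta=0,\qquad -\mathcal NP=\tfrac32b'c_0r^{1/2}(1+o(1))\ \text{ at }\theta=\pi .
\]
We take $\varpi=-\mathcal NP$ at $\theta=\pi$ and $\varpi=0$ at $\theta=0$, so that the sign conditions hold. On passing to the scale $t$, both errors in (P2) become $O(t^{J/2+1/4}|\log t|^C)$. Green's formula gives the first assertion.

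At the scale $t$ we have $|\Pi_t-\Pi^0|\leq Ct$ and $|\sigma_t|=|\sigma|t^{\mu-3/2}\leq t^{3/4}$. The convergence therefore follows from (P1). By (P1), \eqref{eq:cov} and \eqref{eq:quasi}, the left-hand side of \eqref{eq:quad} is at most
\[
Ct^{3/2}|\log t|^C|\sigma_t|(|\sigma_t|+t)^{1/2}\leq C|\sigma|t^{\mu+3/8}|\log t|^C .\qedhere
\]
\end{proof}

The functions $S[\sigma]$ account for all solutions of the linearized problem. We postpone the proof of this to the Appendix.

\begin{lem}[Linear classification]\label{lem:class}
Let $\frac74\leq\nu<\nu'\leq J/2$ with $\nu'-\nu<1$ and $\nu,\nu'\notin\mathbb Z+\frac12$. Let $\Z$ be the space of solutions of the global mixed problem, with $A=a(q)$ and $\Lambda=\Lambda_{h_q}$, which satisfy $|v|\leq C\max\{|\xi|^\nu,|\xi|^{\nu'}\}$ for some $C$.

If $(\nu,\nu')$ contains some $\mu\in\mathbb Z+\frac12$, then $S$ is an isomorphism from the parameters of order $\mu$ onto $\Z$. Otherwise $\Z=\{0\}$.
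\end{lem}

By its definition $\Z$ is invariant under dilations. Hence \eqref{eq:quasi} gives, for $v=S[\sigma]\in\Z$ and all $R,t>0$,
\begin{equation}\label{eq:Zgrowth}
\sup_{Q^+_{Rt}}|v|\leq CR^\mu(1+|\log R|)^C\sup_{Q_t^+}|v|,\qquad |\sigma|\leq Ct^{-\mu}(1+|\log t|)^C\sup_{Q_t^+}|v| .
\end{equation}
The constants are uniform, because $S$ depends continuously on $q$.

\subsection{Expansions of all orders}

\begin{prop}\label{prop:all}
Let $\nu\in\frac74+\frac15\mathbb N_0$ with $\nu\leq J/2$. For each $q$ there is an admissible parameter $\Pi$ such that $|u_q-P[\Pi]|\leq C|\xi|^\nu$ in $Q_{t_1}^+$. The constants $C$, $t_1$ and the size of $\Pi$ are uniform in $q$.
\end{prop}

\begin{proof}
For $\nu=7/4$ we take $\Pi=\Pi^0$. Indeed, Proposition \ref{prop:first} applies with $\alpha=3/4$, and $P[\Pi^0]-h_q=O(|\xi|^2)$ by \eqref{eq:cov} and (P1).

Assume the assertion for $\nu$, and let $\nu'=\nu+\frac15\leq J/2$. Neither number lies in $\mathbb Z+\frac12$. Let $\Z$ and $\mu\geq5/2$ be as in Lemma \ref{lem:class}. If $\Z=\{0\}$, all parameters $\sigma$ below are zero. Put
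\[
E(t)=\min_{v\in\Z}\ \sup_{Q_t^+}|u_q-P[\Pi]-v|\leq Ct^\nu .
\]

\emph{Step 1: The nonlinear error.} Suppose that $S[\sigma]\in\Z$ and $\sup_{Q_t^+}|S[\sigma]|\leq Ct^\nu$. By \eqref{eq:Zgrowth}, $|\sigma|\leq Ct^{\nu-\mu}|\log t|^C\leq t^{-1/4}$ for small $t$. So Lemma \ref{lem:curved} applies. It shows that $P[\Pi+\sigma]\circ\delta_t$ is an $o(t^{\nu'})$-profile in each $Q_R$, and that
\begin{equation}\label{eq:negl}
\sup_{Q^+_{Rt}}\big|P[\Pi+\sigma]-P[\Pi]-S[\sigma]\big|=o(t^{\nu'}).
\end{equation}

\emph{Step 2: We show that $E(t)\leq Ct^{\nu'}$.} Suppose that this fails. We select scales as in \eqref{eq:select}, now with the weight $t^\nu\max\{t,t_*\}^{\nu'-\nu}$. This gives $q_k\to q_\infty$ and $t_k\to0$ such that $E_k=E(t_k)$ satisfies
\[
t_k^{\nu'}=o(E_k),\qquad E(Rt_k)\leq2E_k\max\{R^\nu,R^{\nu'}\}\quad\text{for }0<R\le t_1/t_k .
\]
Let $S[\sigma_k]$ attain $E_k$, and set
\[
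v_k=E_k^{-1}\big(u_{q_k}-P[\Pi]-S[\sigma_k]\big)\circ\delta_{t_k}.
\]
The minimizers at the scales $t$ and $2t$ differ by at most $2E(2t)$ on $Q_t^+$. We sum these differences using \eqref{eq:Zgrowth}. Since $\nu<\mu<\nu'$, the logarithms are absorbed, and $|v_k|\leq C\max\{|\xi|^\nu,|\xi|^{\nu'}\}$.

By \eqref{eq:negl}, $v_k$ differs by $o(1)$, locally uniformly, from $E_k^{-1}(u_{q_k}-P[\Pi+\sigma_k])\circ\delta_{t_k}$. In view of \eqref{eq:flat} and Lemma \ref{lem:curved}, we may apply Lemma \ref{lem:lin} (ii) after division by $t_k^{3/2}$, with $\epsilon_k=t_k^{-3/2}E_k\to0$. Thus a subsequence of $v_k$ converges in $L^2_{loc}$ to an element $v$ of the space $\Z$ at $q_\infty$.

The spaces $\Z$ are dilation invariant and continuous in $q$. So there are $\sigma_k'$ with
\[
E_k^{-1}S[\sigma_k'-\sigma_k]\circ\delta_{t_k}\to v\quad\text{locally uniformly}.
\]
As $E_k\leq Ct_k^\nu$, Step 1 applies to $\sigma'_k$ too. Hence $(u_{q_k}-P[\Pi+\sigma_k'])\circ\delta_{t_k}$ is $o(E_k)$ in $L^2(Q_2^+)$. By Lemma \ref{lem:lin} (i) it is $o(E_k)$ in $L^\infty(Q_1^+)$. Using \eqref{eq:negl} once more, we obtain $E_k=o(E_k)$, which is absurd.

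\emph{Step 3: Conclusion.} By Step 2, \eqref{eq:Zgrowth} and $\nu'>\mu$, the minimizers at dyadic scales converge to some $S[\sigma]$ with $|\sigma|\leq C$, and
\[
|u_q-P[\Pi]-S[\sigma]|\leq C|\xi|^{\nu'}.
\]
By \eqref{eq:quad}, $\Pi+\sigma$ has the required property for $\nu'$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:fb}]
\emph{Step 1: Approximation by smooth hypersurfaces.} Since $J$ is arbitrary, $\nu$ in Proposition \ref{prop:all} can be taken arbitrarily large. Let $G$ be the first entry of the parameter obtained at $q$, and put $F_q=(s-G(\eta))\circ\Theta_q^{-1}$. These functions are bounded in every $C^k$, uniformly in $q$. They satisfy $F_q(q)=0$ and $X_1F_q(q)=1$. On $\M$, near $q$, the function $P[\Pi]\circ\Theta_q^{-1}$ is comparable to $(F_q)_+^{3/2}$.

Let $q'\in\Gamma_u$ with $t=d(q,q')$ small. From $u(q')=0$ we get $F_q(q')\leq Ct^{2\nu/3}$. Suppose now that $F_q(q')=-\delta<0$, so that $\delta\le Ct$. For a small fixed $c$, the point $q''=\exp(c\delta X_1)q'\in\M$ still satisfies $F_q(q'')\leq0$. Hence $u(q'')\leq Ct^\nu$. On the other hand, Proposition \ref{prop:first} at the regular point $q'$ gives $u(q'')\geq c'\delta^{3/2}$. Altogether $|F_q(q')|\leq Ct^{2\nu/3}$.

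By (F3), $d(q,q')\leq C\|q-q'\|^{1/k_0}$, where $\|\cdot\|$ is the Euclidean norm. For each $k$ we may therefore choose $\nu$ so that
\begin{equation}\label{eq:Whitney}
|F_q(q')|\leq C_k\|q-q'\|^k\quad\text{for all }q'\in\Gamma_u\text{ close to }q .
\end{equation}

\emph{Step 2: The free boundary is a graph.} Choose coordinates $(x_1,x'')$ on $\M$ near $p$ in which $X_1=\p_{x_1}$. By \eqref{eq:Whitney} with $k=2$, each $x_1$-line meets $\Gamma_u$ at most once in a small neighborhood of $p$. Moreover, $\|q-q'\|\leq C\|x''(q)-x''(q')\|$ for free boundary points there.

The functions $t^{-3/2}u_p\circ\delta_t$ converge uniformly to $h_p$. Their horizontal gradients are equicontinuous by Theorem \ref{thm:opt}, and so converge as well. For small $t$ it follows that $u>0$ at $\exp(tX_1)p$, and that the flux is nonzero at $\exp(-tX_1)p$. A neighborhood in $\M$ of the second point thus lies in the contact set. Hence every $x_1$-line passing close to $p$ meets $\Gamma_u$.

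So $\Gamma_u$ is a Lipschitz graph $x_1=\gamma(x'')$ near $p$. The sets $\{F_q=0\}\cap\M$ are uniformly smooth graphs near $q$. By \eqref{eq:Whitney}, at every point $x_0''$ the function $\gamma$ agrees with a polynomial of degree less than $k$ up to an error $C_k\|x''-x_0''\|^k$. By the converse of Taylor's theorem, $\gamma\in C^{k-1,1}$ for every $k$.

The lifted free boundary is therefore smooth and of codimension two. It is locally the product of the original one with $\R^{N-n}$, so the same holds for the original problem.
\end{proof}

\section{Appendix}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
We use H\"ormander's estimate
\[
\|w\|_{H^{\epsilon_1}}\leq C(\|Xw\|_{L^2}+\|w\|_{L^2})
\]
for functions supported in a fixed compact set \cite{Ho67,Ko73}. The exponent $\epsilon_1>0$ depends on the step. The constant depends on finitely many derivatives of the fields and on a lower bound for the determinant of the commutator frame. By (F2) it is uniform for the fields $X^{p,t}$.

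Let $D=\|X\zeta\|_{L^2(\G^+)}+\|\zeta\|_{L^2(\G^+)}$. Integrating $\diver(\zeta^2X_m)$ over $\{y>c\}$ gives $\int_{\{y=c\}}\zeta^2\leq CD^2$ for all $c\geq0$. Let $\chi_\delta(y)$ be a cut-off which vanishes for $y<\delta$ and equals one for $y>2\delta$. Then
\[
\|\chi_\delta\zeta\|_{H^{\epsilon_1}}\leq C\delta^{-1}D,\qquad\|(1-\chi_\delta)\zeta\|_{L^2(\G^+)}\leq C\delta^{1/2}D .
\]
A Euclidean translation of length $b\le 1$ thus changes the zero extension of $\zeta$ by at most $C(b^{\epsilon_1}\delta^{-1}+\delta^{1/2})D$ in $L^2$. Taking $\delta=b^{2\epsilon_1/3}$ proves (i) for any $\epsilon_0<\epsilon_1/3$.

For (ii), the definition and Young's inequality give
\[
\int\chi^2|X(v-c)_+|^2\leq C(1+\|X\chi\|_\infty^2)\int_{\operatorname{supp}\chi}(v-c)_+^2+C\epsilon^2\,|\{v>c\}\cap\operatorname{supp}\chi| .
\]
For $c=0$ this is the gradient bound. By (i), a Sobolev inequality holds with an exponent larger than $2$. De Giorgi's iteration then gives the sup bound.
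\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compact}]
The convergences follow from Lemma \ref{lem:energy} (i), (F2) and \eqref{eq:div}.

We use three approximations on $\G^+$.
\begin{itemize}
\item[(a)] Averages of the left translates $\zeta(\omega\,\cdot)$ against a smooth kernel supported in $\G^+$ commute with $Y$ and preserve nonnegativity. They are smooth up to $\G'$, and converge to $\zeta$ in $S^{1,2}$ as the kernel concentrates at the origin.
\item[(b)] Where the trace of $\zeta$ vanishes, $\chi_\delta\zeta\to\zeta$ in $S^{1,2}$. This follows from Hardy's inequality along $Y_m$.
\item[(c)] The edge of a half-space $\Lambda$ is given by two linear equations in $\xi^h$. A logarithmic cut-off in these two variables removes the edge from the support of a bounded $\zeta$, with an arbitrarily small error in $S^{1,2}$.
\end{itemize}
Truncation, followed by (c), (b) and (a), proves the last statement of the lemma.

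Now let the $v_k$ be $o(1)$-solutions. Let $w$ be smooth with $w\geq0$ on $\G'$, and let $\chi$ be a cut-off with values in $[0,1]$. Then $\chi(w-v_k)$ is admissible for $v_k$. Weak lower semicontinuity gives $\B_A(v,\chi(w-v))\geq0$. Applying (a) to $w_+$, and (b) and (a) to $w_-$, we extend this inequality to all $w\in S^{1,2}_{loc}$ with nonnegative trace. Finally we take $w=v+\zeta$, with $\chi=1$ on the support of $\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:class}]
Throughout, $z=s-G^0(\eta)+\tau^0y$. It is a linear function of $\xi^h$.

\emph{Step 1: The functions $S[\sigma]$ are solutions.} Let $\sigma$ have order $\mu\leq J/2$. Differentiating the construction, we see that $S[\sigma]$ is a finite sum of terms $r^\kappa(\log r)^l\varphi(\theta,\eta)$. Here $\kappa\geq1/2$, and there is no logarithm for $\kappa=1/2$. By \eqref{eq:quasi}, each smooth coefficient $\varphi$ is homogeneous of degree $\mu-\kappa$ in $\eta$. It is thus a polynomial in $\eta$.

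The function $S[\sigma]$ vanishes on $\Lambda$. Differentiating the Taylor remainders behind (P2) costs one power of $r$. So the interior residual of $S[\sigma]$ is $O(r^{J-1})$ near the origin, and its flux at $\theta=0$ is $O(r^J)$. Up to polynomials in the logarithm, these two quantities scale with the degrees $\mu-2<J-1$ and $\mu-1<J$. Both therefore vanish, and $S[\sigma]$ is a finite energy solution of the mixed problem.

Let $\sigma$ be a monomial $\eta^I$. If it occurs in $G$, the part of $S[\sigma]$ of highest degree in $\eta$ is $-\frac32c^0\eta^I\Ree z^{1/2}$. If it occurs in $c_j$, this part is $\eta^I\Ree z^{3/2+j}$. In particular $S$ is injective.

\emph{Step 2: Solutions are polynomials in $\eta$.} Let $v$ be a solution with $|v|\leq C(1+|\xi|)^{\nu'}$. It is smooth in $\G^+$ by hypoellipticity. The edge $\{z=0\}$ is a subgroup, and left translation by any of its elements $\omega$ preserves the problem. After dilating $Q_R$ to $Q_1$, this translation is within $O(1/R)$ of the identity in $C^1$. Lemma \ref{lem:energy} therefore gives, for large $R$,
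\[
\sup_{Q_R^+}|v(\omega\,\cdot)-v|\leq C_\omega R^{-\epsilon_0}\sup_{Q_{8R}^+}|v| .
\]
Iterating, we find that the $k$-th differences of $v$ vanish once $k\epsilon_0>\nu'$.

On the Lie algebra of the edge, the smooth function $Z\mapsto v(\exp(Z)\xi)$ is thus a polynomial of degree less than $k$ on each line through the origin. Hence it is a polynomial. The group law is polynomial and triangular, so $v=\sum_I\eta^Iv_I(z)$ is a finite sum. Its coefficients lie in $W^{1,2}_{loc}$ up to the boundary. They satisfy $v_I=O(|z|^{\nu'-|I|})$ at infinity, where $|I|$ is the degree of $\eta^I$.

\emph{Step 3: Induction on the degree.} In the coordinates $(z,\eta)$, each $Y_i$ is the sum of a constant coefficient derivative in $z$ and of terms which lower the degree in $\eta$. So the coefficients $v_I$ with maximal $|I|$ solve the planar mixed problem for $\Delta_z$. They are therefore combinations of the functions $\Ree z^{1/2+j}$ with $j\geq0$ and $|I|+\frac12+j<\nu'$.

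By Step 1 we can remove them by subtracting functions $S[\sigma]$ of orders below $\nu'$. This lowers the degree in $\eta$ and preserves the growth at infinity. After finitely many steps,
\[
v=\sum_{\mu<\nu'}S[\sigma_\mu],\qquad \sigma_\mu\text{ of order }\mu .
\]
If $v=O(|\xi|^\nu)$ at the origin, then \eqref{eq:quasi} shows that the lowest nonzero term has $\mu>\nu$. Conversely, \eqref{eq:quasi} gives $S[\sigma]\in\Z$ whenever the order of $\sigma$ lies in $(\nu,\nu')$.
\end{proof}

\end{document}
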